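# Resolution of Singularities on Wiener Space and Dimension-Free Critical Exponents

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a polynomial in $n$ real variables, resolution of singularities determines which negative powers are integrable, how the sublevel sets grow, and how the oscillatory integrals decay. The standard procedures, including the elementary one of Greenblatt [G], use induction on the dimension. They give no information when $n$ is infinite, and the list of exponents they permit grows with $n$. Polynomials in infinitely many variables nevertheless occur throughout analysis, as multiple Wiener–Itô integrals, iterated integrals of Brownian motion, and Wick polynomials of Gaussian fields.

In this paper the dimension is removed from the theory. We show that any finite collection of polynomial functionals of a Gaussian process factors exactly through a finite-dimensional random vector with a Schwartz density. The singularities can then be resolved in that finite-dimensional space. No nondegeneracy hypothesis is made.

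Two applications are given. The first extends the theorem on critical integrability exponents in [G] to Wiener space. The second describes the singularities of the law of an arbitrary polynomial functional and gives a full stationary phase expansion. Both also say something in finite dimensions: below any fixed bound, the possible exponents form a finite set that depends on the degree and not on the number of variables.

Let $X_1,X_2,\dots$ be independent standard Gaussian variables. Let $\mathcal P_d$ be the $L^2$ closure of the real polynomials of degree at most $d$ in finitely many of them. Thus $\mathcal P_d$ is the sum of the Wiener chaoses of orders $0,\dots,d$. Put $\mathcal P=\bigcup_d\mathcal P_d$, and let $\partial_i$ denote differentiation in $X_i$.

**Definition:** An *amplitude* is a real random variable $\psi$ that has, for each $n$, a version smooth in $(X_1,\dots,X_n)$, and whose partial derivatives of all orders $\ge0$ belong to every $L^p$, $p<\infty$.

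The amplitudes form an algebra containing $\mathcal P$. For an amplitude $\psi\ge0$ we consider

$$I(\epsilon)=\mathbb E\Big[\psi\prod_{l=1}^m|F_l|^{-\epsilon_l}\Big],\qquad \epsilon\in\mathbb R^m. \tag{1.1}$$

If $\phi\in C_c^\infty(\mathbb R^n)$, then $\phi$ divided by the Gaussian density is an amplitude. So (1.1) includes the usual local integrals against Lebesgue measure.

**Theorem 1.1:** *Let $F_1,\dots,F_m\in\mathcal P_d$ be nonzero, and let $\psi\ge0$ be an amplitude.*

**a)** *There is a finite, possibly empty, list of inequalities $\sum_l s_{il}\epsilon_l<t_i$ such that $I(\epsilon)<\infty$ exactly when all of them hold. The $s_{il}$ are nonnegative integers and the $t_i$ are positive integers.*

**b)** *For each $M$ there is a constant $C(d,m,M)$, independent of the $F_l$ and of $\psi$, such that on the cube $\max_l|\epsilon_l|\le M$ one can use a list with all $s_{il},t_i\le C(d,m,M)$.*

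In particular, as $f$ runs over the real polynomials of degree at most $d$ in any number of variables, its local critical integrability exponents take only finitely many values below $M$. Some bound $M$ is needed, since $x_1^2+\dots+x_n^2$ has exponent $n/2$.

For an infinite-dimensional example, let $A_1,A_2$ be independent Lévy areas. Their joint density is smooth and positive, so $A_1^2-A_2^3$ has the exponent $5/6$ of the cusp. For the functional $\int_0^1B_t^2\,dt$ of Brownian motion the list is empty.

Bounded degree cannot be dispensed with. Let $F=\sum_i c_iX_i^{2a_i}$, where $0<c_i\le 2^{-i}i^{-2a_i}$ and the positive integers $a_i$ satisfy $\beta=\sum_i1/(2a_i)<\infty$. Keeping finitely many terms gives $\mathbb P(F\le s)=O(s^{\beta'})$ for every $\beta'<\beta$. The event that $|X_i|\le is^{1/(2a_i)}$ for all $i$ gives $\mathbb P(F\le s)\ge cs^\beta$ for $s<1$. The critical exponent is therefore $\beta$, which can be any positive real number.

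The second application is as follows.

**Theorem 1.2:** *Let $F=(F_1,\dots,F_m)\in\mathcal P_d^m$. For an amplitude $\psi$, let $\mu_\psi$ be the image under $F$ of the measure $\psi\,d\mathbb P$.*

**a)** *There is a closed semialgebraic set $Z\subset\mathbb R^m$ of dimension less than $m$, outside of which every $\mu_\psi$ has a $C^\infty$ density.*

**b)** *Suppose $m=1$, so that $Z$ is finite, and suppose $F$ is not constant. There are integers $q\ge1$ and $L\ge0$, depending only on $F$, with the following property. The measure $\mu_\psi$ has a density $h$, and at each $c\in Z$ there are termwise differentiable expansions*

$$h(c\pm u)\sim\sum_{\alpha\in q^{-1}\mathbb Z_{>0}}\ \sum_{l=0}^L a^{\pm}_{c\alpha l}\,u^{\alpha-1}(\log u)^l\qquad(u\to0^+). \tag{1.2}$$

*Moreover*

$$\mathbb E\big[\psi e^{i\lambda F}\big]\sim\sum_{c\in Z}e^{i\lambda c}\sum_{\alpha\in q^{-1}\mathbb Z_{>0}}\ \sum_{l=0}^L b_{c\alpha l}\,\lambda^{-\alpha}(\log\lambda)^l\qquad(\lambda\to+\infty). \tag{1.3}$$

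**c)** *If a term of (1.2) or (1.3) with $\alpha<M$ has a nonzero coefficient, then $l$ and the denominator of $\alpha$ are bounded in terms of $d$ and $M$ alone.*

**Definition:** For $0\le k\le\infty$, let $\mathcal S^k(\mathbb R^r)$ consist of the $C^k$ functions whose derivatives of order at most $k$ decay faster than any power of $|y|$. Thus $\mathcal S^\infty$ is the Schwartz class. A random vector $G$ in $\mathbb R^r$ is *of class $k$* if, for every amplitude $\psi$, the image of $\psi\,d\mathbb P$ under $G$ has a density in $\mathcal S^k(\mathbb R^r)$.

Both theorems come from the following factorization.

**Main Theorem:** *Let $F=(F_1,\dots,F_m)\in\mathcal P_d^m$, where $d\ge1$.*

(1) *There are an integer $r\ge1$, a vector $G\in\mathcal P_d^r$ of class $\infty$, and a polynomial map $P:\mathbb R^r\to\mathbb R^m$ of degree at most $d$, such that $F=P(G)$ almost surely.*

(2) *For every function $k:\mathbb N\to\mathbb N$ there is a number $r_0$, depending only on $d$, $m$ and $k$, such that $F$ has a representation $F=P(G)$ as above with $r\le r_0$ and with $G$ of class $k(r)$.*

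The proof also gives a purely algebraic condition for smoothness of a law.

**Corollary:** *If $F\in\mathcal P_d$, $d\ge1$, is not a polynomial in finitely many elements of $\mathcal P_{d-1}$, then $F$ has a Schwartz density.*

We next describe the earlier work and the origin of the methods. In a fixed finite dimension, with compactly supported amplitudes, Theorem 1.1a) and Theorem 1.2b) are classical consequences of Hironaka's theorem [H]; see [At], [BGe], [AGV] and [I]. An elementary proof of the former is in [G].

On Wiener space, Shigekawa [Sh] proved that nonconstant elements of $\mathcal P$ have absolutely continuous laws, and Kusuoka [Ku] treated vectors. Carbery and Wright [CW] obtained dimension-free sublevel estimates with exponent $1/d$. Bogachev, Kosov and Zelenov [BKZ] proved fractional smoothness of the density. These results give the regularity common to all polynomials of a given degree, rather than the behavior of an individual one.

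Higher regularity is known under further hypotheses. Examples are Malliavin's nondegeneracy condition [N] and, in the work of Herry, Malicet and Poly [HMP], closeness to a Gaussian law. Stationary phase on Wiener space was studied by Malliavin and Taniguchi [MT].

The nearest predecessor of the Main Theorem that we know of is Kane's structure theorem [Ka]. It approximates a Gaussian polynomial by a function of boundedly many polynomials whose joint law is diffuse at a prescribed scale. Critical exponents require an exact identity, valid at all scales at once, together with a smooth density.

The idea of rewriting polynomials in terms of others that cannot be decomposed further is due to Schmidt [Sc]. It was developed by Green and Tao [GT], Ananyan and Hochster [AH], and Kazhdan and Ziegler [KZ]. Erman, Sam and Snowden [ESS] used derivations to show that rings of forms in infinitely many variables are polynomial rings, and they used ultraproducts to deduce uniform bounds. We use both of their ideas; Lemma 2.1 is a relative version of their theorem. The integration by parts in section 4 is the standard one of Malliavin calculus.

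The proof runs along the following lines. We take for $G$ functionals whose leading terms are linearly independent modulo products. In section 2 we show that the partial derivatives of such a leading term cannot all lie in an ideal generated by finitely many forms of lower positive degree. In section 3 this lets us select an arbitrarily long sequence of derivatives of $G$, each involving generators of lower degree that were absent from its predecessors.

By induction on the degree, those generators have a bounded joint density. Hence it is very unlikely that all the selected derivatives are small. Integration by parts then gives the smoothness of the law of $G$ in section 4. The applications are proved in section 5.

Two limitations should be pointed out. The uniformity in Theorems 1.1b) and 1.2c) concerns exponents only, and we do not obtain uniform constants in the corresponding estimates. Also, $r_0$ comes from a compactness argument and is not computed.

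## 2. Beginning the proof of the Main Theorem: a division lemma for leading terms

We recall some standard facts from [J]. All $L^p$ norms with $p<\infty$ are equivalent on $\mathcal P_d$, so multiplication $\mathcal P_d\times\mathcal P_e\to\mathcal P_{d+e}$ is continuous. Each $F\in\mathcal P_d$ has an orthogonal expansion $\sum_{|\alpha|\le d}c_\alpha H_\alpha(X)$ in products of monic Hermite polynomials. Each $\partial_i$ is a derivation of $\mathcal P$ and is continuous from $\mathcal P_d$ to $\mathcal P_{d-1}$.

Let $R_e$ be the space of all formal sums $\sum_{|\alpha|=e}c_\alpha x^\alpha$ in the variables $x_1,x_2,\dots$, with no restriction on the real coefficients. Then $R=\bigoplus_eR_e$ is a graded algebra. Define the leading term of $F\in\mathcal P_d$ by

$$\sigma_d(F)=\sum_{|\alpha|=d}c_\alpha x^\alpha\in R_d .$$

The kernel of $\sigma_d$ is $\mathcal P_{d-1}$. We also have

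$$\sigma_{d+e}(FF')=\sigma_d(F)\sigma_e(F'),\qquad \sigma_{d-1}(\partial_iF)=\partial_i\sigma_d(F).$$

These identities hold for polynomials in finitely many variables, and they pass to limits coefficient by coefficient. Hence $B=\bigoplus_d\mathcal P_d/\mathcal P_{d-1}$ is identified with a graded subalgebra of $R$ that is stable under each $\partial_i$.

The infinite sums that we need to form make sense in $R$, but they need not be leading terms of random variables. The next lemma deals with this. We write $R_+$ and $B_+$ for the ideals generated by the homogeneous elements of positive degree.

**Lemma 2.1:** *There is a homomorphism of graded algebras $\Pi:R\to B$ that is the identity on $B$.*

**Proof:** By induction on $e\ge1$ we choose sets $Y_e\subset B_e$ and $W_e\subset R_e$ with three properties.

1) $Y_e$ gives a basis of $B_e/(B_+^2)_e$.

2) The disjoint union $Y_e\cup W_e$ gives a basis of $R_e/(R_+^2)_e$.

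3) Regard the chosen elements as independent variables, weighted by their degrees. Then evaluation, from the polynomial ring in these variables to $R$, is bijective in degrees at most $e$.

Suppose this has been done in degrees less than $e$. Let $Q$ be a weighted homogeneous polynomial of degree $e$ in the variables chosen so far, and let $g\in R_e$ be its value. We claim that

$$g\in B\ \Longrightarrow\ Q\text{ contains no }W\text{-variable},\qquad\qquad g=0\ \Longrightarrow\ Q=0. \tag{2.1}$$

By 3), each $\partial_i$ lifts to a derivation $D_i$ of the polynomial ring in these variables. For a variable $y$, the polynomial $D_iy$ contains only variables of degree less than $\deg y$. In degrees less than $e$, the algebra $B$ is generated by the $Y$-variables. So if $y$ is a $Y$-variable, $D_iy$ contains only $Y$-variables. For the same reason $D_iQ$ contains only $Y$-variables if $g\in B$. If $g=0$, then $D_iQ=0$.

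Suppose $g\in B$ and $Q$ contains a $W$-variable. Choose one, $z$, of largest degree, and let $\theta=\partial/\partial z$. For every variable $y$ occurring in $Q$, the polynomial $D_iy$ does not contain $z$, and $\theta y$ is constant. Thus the derivation $\theta D_i-D_i\theta$ annihilates all these variables. It follows that

$$D_i\theta Q=\theta D_iQ=0\qquad\text{for all }i.$$

So the value of $\theta Q$ is a form of positive degree whose partial derivatives all vanish, and it is therefore zero. Its degree is less than $e$, so 3) gives $\theta Q=0$. This contradicts the choice of $z$.

If $g=0$ and $Q\ne0$, we take for $z$ a variable of largest degree in $Q$ and reach the same contradiction. This proves (2.1).

The first half of (2.1) says that $B_e\cap R_+^2=(B_+^2)_e$. Hence a set $Y_e$ satisfying 1) can be completed by a set $W_e$ so that 2) holds. Evaluation is then surjective in degree $e$. It is injective in that degree by 2) and the second half of (2.1). This completes the induction.

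We have shown that $R$ is the polynomial ring in all the $Y$- and $W$-variables, and that $B$ is the polynomial ring in the $Y$-variables. Define $\Pi$ by setting the $W$-variables equal to zero. ∎

**Lemma 2.2:** *Let $g\in B_e$ with $e\ge1$, and let $v_1,\dots,v_s\in B$ be homogeneous, where $s\ge0$. If every $\partial_ig$ lies in the ideal $(v_1,\dots,v_s)$ of $B$, then so does $g$.*

**Proof:** Write $\partial_ig=\sum_jv_jc_{ij}$, with $c_{ij}$ homogeneous of degree $e-1-\deg v_j$. The sum $u_j=\sum_ix_ic_{ij}$ defines an element of $R$, since each monomial receives only finitely many contributions. Euler's identity gives $eg=\sum_jv_ju_j$. Applying $\Pi$, we obtain $eg=\sum_jv_j\Pi(u_j)$. ∎

## 3. Defining regular systems and constructing them

The construction of this section will be applied both to $\mathcal P$ and to an ultrapower of $\mathcal P$, so we carry it out abstractly.

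Let $\mathbb K$ be a field, and let $A=\bigcup_{e\ge0}A_e$ be a filtered commutative $\mathbb K$-algebra with $A_0=\mathbb K$ and $A_{-1}=0$. Let $\Delta$ be a set of derivations of $A$ taking each $A_e$ into $A_{e-1}$. They act on the graded algebra $B=\bigoplus_eA_e/A_{e-1}$. We assume the following.

**(E)** *If $g\in B_e$ with $e\ge1$, if $v_1,\dots,v_s\in B$ are homogeneous with $s\ge0$, and if $\partial g\in(v_1,\dots,v_s)$ for every $\partial\in\Delta$, then $g\in(v_1,\dots,v_s)$.*

By Lemma 2.2, this holds for $A=\mathcal P$ and $\Delta=\{\partial_1,\partial_2,\dots\}$.

For each $e\ge1$, choose elements of $A_e$ whose classes form a basis of $B_e/(B_+^2)_e$. We call them the *generators of weight $e$*. By induction on $e$,

$$\text{every element of }A_e\text{ is a polynomial of weighted degree at most }e\text{ in finitely many generators.} \tag{3.1}$$

A *system* is a finite tuple $G=(G_1,\dots,G_r)$ with assigned weights $d_j\ge1$ such that $G_j\in A_{d_j}$. We write $J_e=\{j:d_j=e\}$. The following definition is recursive in the largest weight.

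**Definition:** A system $G$ is *$N$-regular* if it satisfies a) and b) below.

**a)** There is a finite set $\Delta_0\subset\Delta$ for which the linear map

$$\mathbb K^{J_1}\to\mathbb K^{\Delta_0},\qquad t\mapsto\Big(\sum_{j\in J_1}t_j\,\partial G_j\Big)_{\partial\in\Delta_0}$$

is injective.

**b)** For each $e\ge2$ with $J_e\neq\emptyset$, there exist:

- a system $G'$ of some length $r'$, with all weights less than $e$, that is $N'$-regular for some $N'>8e3^er'$;
- a partition of the corresponding weighted variables $y_1,\dots,y_{r'}$ into blocks $V_1,\dots,V_N$;
- finite sets $\Delta_1,\dots,\Delta_N\subset\Delta$.

These are required to satisfy two conditions for each $1\le n\le N$.

**b1)** If $\partial\in\Delta_n$ and $d_j\le e$, then $\partial G_j=P_{n,\partial,j}(G')$. Here $P_{n,\partial,j}$ is a polynomial of weighted degree at most $d_j-1$ in the variables of $V_1\cup\dots\cup V_n$.

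**b2)** For each nonzero $t\in\mathbb K^{J_e}$ there is a $\partial\in\Delta_n$ such that $\sum_{j\in J_e}t_jP_{n,\partial,j}$ contains a monomial of weighted degree $e-1$ in the variables of $V_n$ alone.

Condition b2), like a), asserts that a certain linear map on a finite-dimensional space is injective. Thus $N$-regularity is witnessed by finitely many identities in $A$ and the nonvanishing of finitely many determinants.

**Lemma 3.1:** *A system of distinct generators is $N$-regular for every $N$.*

**Proof:** We use induction on the largest weight. For $t\in\mathbb K^{J_e}$, let $g_t\in B_e$ be the class of $\sum_{j\in J_e}t_jG_j$. If $t\neq0$, then $g_t\notin B_+^2$.

Take $e=1$ first. By (E) with $s=0$, the kernels of the linear maps $t\mapsto\partial g_t$, $\partial\in\Delta$, have trivial intersection. Finitely many of them already have trivial intersection, and this gives a).

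Now let $e\ge2$. Suppose that disjoint finite sets $V_1,\dots,V_{n-1}$ of generators of weight less than $e$ have been chosen. Let $\mathfrak a\subset B$ be the ideal generated by their classes. The part of $\mathfrak a$ of degree $e$ lies in $B_+^2$, so $g_t\notin\mathfrak a$ when $t\neq0$.

By (E), the kernels of the maps $t\mapsto\partial g_t \bmod\mathfrak a$ have trivial intersection. Choose a finite set $\Delta_n$ for which this is still true. Using (3.1), write each $\partial G_j$ with $\partial\in\Delta_n$ and $d_j\le e$ as a polynomial $P_{n,\partial,j}$ in the generators, of weighted degree at most $d_j-1$. Let $V_n$ consist of the generators that occur in these polynomials and are not in an earlier block. Then b1) holds.

Given $t\ne0$, choose $\partial\in\Delta_n$ with $\partial g_t\notin\mathfrak a$. The element $\partial g_t$ is the value in $B$ of the part of weighted degree $e-1$ of $\sum_{j\in J_e}t_jP_{n,\partial,j}$. If every monomial of that part contained a variable from an earlier block, this value would lie in $\mathfrak a$. So b2) holds.

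After $N$ steps, let $G'$ list the generators in $V_1\cup\dots\cup V_N$. By the induction hypothesis it is $N'$-regular for every $N'$. ∎

## 4. Integrating by parts, finishing the proof of the Main Theorem

We first record a sublevel set estimate.

**Lemma 4.1:** *Let $Q$ be a real polynomial of degree at most $d$ on $\mathbb R^v$, with some coefficient of absolute value at least $\gamma>0$. Then*

$$\int_{\{|Q|\le\eta\}}(1+|y|)^{-v-2}\,dy\le C_{v,d}\,(\eta/\gamma)^{1/d}.$$

**Proof:** On the unit cube centered at $y_0\in\mathbb Z^v$ we have $\sup|Q|\ge c\gamma(1+|y_0|)^{-d}$, by Taylor expansion about $y_0$ and equivalence of norms. The Remez inequality of [BG] states that the subset of a unit cube on which $|Q|\le\tau\sup|Q|$ has measure at most $C_{v,d}\tau^{1/d}$. So this cube contributes at most $C(1+|y_0|)^{-v-1}(\eta/\gamma)^{1/d}$. Now sum over $y_0$. ∎

**Lemma 4.2:** *Let $G$ be an $N$-regular system in $\mathcal P$, of length $r$ and with weights at most $d$. If $k\ge0$ is an integer and $N>8d3^d(r+k)$, then $G$ is of class $k$.*

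**Proof:** We again use induction on the largest weight. Constants may depend on $G$, on the data in the definition of regularity, and on the amplitude.

Let $I$ be the finite set of indices of all the derivations in the sets $\Delta_0,\dots,\Delta_N$, for all $e$. For a unit vector $t\in\mathbb R^r$ put

$$G_t=\sum_jt_jG_j,\qquad \xi_t=(\partial_iG_t)_{i\in I}.$$

Let $\kappa=N/(d3^d)$. The main step is to show that

$$\mathbb P(|\xi_t|\le s)\le Cs^{\kappa}\qquad(0<s<1), \tag{4.1}$$

uniformly in $t$. It is enough to consider small $s$.

Set $a_e=3^{e-d-1}$, and let $t^{(e)}=(t_j)_{j\in J_e}$. Since $|t|=1$ and $s$ is small, there is an $e\le d$ with $|t^{(e)}|\ge s^{a_e}$. Take the largest one. Then $|t_j|\le s^{3a_e}$ whenever $d_j>e$.

The $\partial_iG_j$ have moments of all orders. So, outside an event of probability $O(s^\kappa)$, we have $|\partial_iG_j|\le s^{-a_1}$ for all $i\in I$ and all $j$. Outside that event, $|\xi_t|\le s$ implies

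$$\Big|\sum_{d_j\le e}t_j\,\partial_iG_j\Big|\le s+rs^{3a_e-a_1}\le Cs^{2a_e}\qquad\text{for all }i\in I. \tag{4.2}$$

If $e=1$, condition a) shows that for some $i$ the left side of (4.2) is a constant of size at least $cs^{a_1}$. Then (4.2) is impossible for small $s$, and (4.1) follows.

Suppose $e\ge2$, and take $G'$ and $V_1,\dots,V_N$ from b). Write $y^{(n)}$ for the variables in $V_n$. By the induction hypothesis $G'$ is of class $0$. Its density is therefore at most

$$C\prod_{n=1}^N\big(1+|y^{(n)}|\big)^{-|V_n|-2}. \tag{4.3}$$

By b2), for each $n$ there is a $\partial\in\Delta_n$ such that in

$$Q_n=\sum_{d_j\le e}t_jP_{n,\partial,j}$$

some monomial in $y^{(n)}$ of weighted degree $e-1$ has a coefficient of size at least $c|t^{(e)}|\ge cs^{a_e}$. The terms with $d_j<e$ do not affect this coefficient, because they have smaller weighted degree.

The coefficient is also unchanged when $y^{(1)},\dots,y^{(n-1)}$ are given arbitrary values and $Q_n$ is viewed as a polynomial in $y^{(n)}$. Indeed, a proper multiple of the monomial would have weighted degree greater than $e-1$, and so cannot occur in $Q_n$.

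The event (4.2) is contained in the event that $|Q_n(G')|\le Cs^{2a_e}$ for every $n$. By b1), $Q_n$ does not depend on the blocks after $V_n$. We use the bound (4.3) and integrate in the order $y^{(N)},y^{(N-1)},\dots,y^{(1)}$. By Lemma 4.1, each integration gives a factor $Cs^{a_e/d}$. The probability is thus at most $Cs^{Na_e/d}\le Cs^\kappa$. This proves (4.1).

Now let $\psi$ be an amplitude and let $\lambda>1$. Take $\chi\in C_c^\infty(\mathbb R^I)$ supported in the unit ball and equal to $1$ on the ball of radius $1/2$. By (4.1) and the Cauchy–Schwarz inequality,

$$\mathbb E\,|\psi\,\chi(\xi_t/s)|\le Cs^{\kappa/2}. \tag{4.4}$$

Put

$$u=\psi\,\big(1-\chi(\xi_t/s)\big),\qquad \omega=\big(1-\chi(2\xi_t/s)\big)\frac{\xi_t}{|\xi_t|^2},\qquad Tv=\sum_{i\in I}(X_i-\partial_i)(\omega_iv).$$

All the functions $T^Ku$, $K\ge0$, vanish where $|\xi_t|<s/2$. On the complementary set we have $\sum_i\omega_i\partial_ie^{i\lambda G_t}=i\lambda e^{i\lambda G_t}$. Gaussian integration by parts in the finitely many variables $X_i$, $i\in I$, therefore gives

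$$\mathbb E\big[ue^{i\lambda G_t}\big]=(i\lambda)^{-K}\,\mathbb E\big[(T^Ku)\,e^{i\lambda G_t}\big].$$

As a function of $\xi_t$, the vector $\omega$ has derivatives of order $j$ of size $O(s^{-1-j})$. The cutoff in $u$ has derivatives of order $j$ of size $O(s^{-j})$. Each term of $T^Ku$ contains $K$ factors of $\omega$ and at most $K$ differentiations. Hence $|T^Ku|$ is bounded by $s^{-2K}$ times a fixed polynomial in the absolute values of the $X_i$, $i\in I$, and of finitely many derivatives of $\psi$ and the $G_j$. It follows that

$$\big|\mathbb E\big[ue^{i\lambda G_t}\big]\big|\le C_K(\lambda s^2)^{-K}. \tag{4.5}$$

Take $s=\lambda^{-1/4}$ and $K$ large. Then (4.4) and (4.5) give

$$\big|\mathbb E\big[\psi e^{i\zeta\cdot G}\big]\big|\le C(1+|\zeta|)^{-\kappa/8}\qquad(\zeta\in\mathbb R^r).$$

Since $\kappa/8>r+k$, Fourier inversion shows that the image of $\psi\,d\mathbb P$ under $G$ has a $C^k$ density $\rho$ whose derivatives of order at most $k$ are bounded. For every multiindex $\beta$, the product $\psi G^\beta$ is also an amplitude, so the same is true of $y^\beta\rho$. Hence $\rho\in\mathcal S^k$. ∎

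**Proof of part (1) of the Main Theorem and of the Corollary:** By (3.1) we can write $F=P(G)$, where $G$ is a nonempty system of distinct generators of weights at most $d$ and $P$ has degree at most $d$. By Lemmas 3.1 and 4.2, $G$ is of class $k$ for every finite $k$. This proves (1).

Under the hypothesis of the Corollary, the class of $F$ in $B_d$ does not lie in $B_+^2$. So $F$ can itself be chosen as a generator, and the same two lemmas apply to it. ∎

**Proof of part (2):** Suppose that no $r_0$ exists. Then for each $\nu$ there is an $F^{(\nu)}\in\mathcal P_d^m$ having no representation of the required kind with $r\le\nu$.

Fix a nonprincipal ultrafilter on $\mathbb N$. Let $\mathbb K$ be the ultrapower of $\mathbb R$, let $A_e$ be the ultrapower of $\mathcal P_e$, and let $A=\bigcup_eA_e$. Let $\Delta$ consist of the derivations defined by the sequences $(\partial_{i(\nu)})_\nu$. The quotient $A_e/A_{e-1}$ is the ultrapower of $\mathcal P_e/\mathcal P_{e-1}$.

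We check (E). Let $g=(g^{(\nu)})$ and $v_j=(v_j^{(\nu)})$ satisfy its hypothesis. For almost every $\nu$, all the $\partial_ig^{(\nu)}$ lie in $(v_1^{(\nu)},\dots,v_s^{(\nu)})$. Otherwise we could choose an exceptional index $i(\nu)$ for almost every $\nu$, and the resulting element of $\Delta$ would violate the hypothesis.

By Lemma 2.2, $g^{(\nu)}=\sum_jv_j^{(\nu)}u_j^{(\nu)}$ for almost every $\nu$, with $u_j^{(\nu)}$ homogeneous of degree $e-\deg v_j$. The sequences $(u_j^{(\nu)})_\nu$ show that $g\in(v_1,\dots,v_s)$.

The results of section 3 therefore apply to $A$. The element $F=(F^{(\nu)})$ of $A_d^m$ equals $P(G)$, where $G$ is a system of $r\ge1$ distinct generators of weights at most $d$, and $P$ is a polynomial map over $\mathbb K$ of degree at most $d$. Fix $N>8d3^d(r+k(r))$. By Lemma 3.1, $G$ is $N$-regular.

This regularity and the equation $F=P(G)$ amount to finitely many identities and finitely many nonvanishing conditions. Each of them holds in almost every coordinate. So for almost every $\nu$ we have $F^{(\nu)}=P^{(\nu)}(G^{(\nu)})$, where $G^{(\nu)}$ is an $N$-regular system of length $r$ in $\mathcal P$. By Lemma 4.2 it is of class $k(r)$. Taking such a $\nu$ with $\nu\ge r$ gives a contradiction. ∎

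## 5. The Proofs of Theorems 1.1 and 1.2

Write $F=P(G)$ as in the Main Theorem, and let $\rho\in\mathcal S^k(\mathbb R^r)$ be the density of the image of $\psi\,d\mathbb P$ under $G$. Here $k=\infty$ if part (1) is used, and $k=k(r)$ if part (2) is used.

Since $\rho$ need not have compact support, we compactify. Put $w=(1+|y|^2)^{-1}$. The map $y\mapsto(w,wy)$ identifies $\mathbb R^r$ with the sphere

$$\Sigma=\{(w,x)\in\mathbb R\times\mathbb R^r:\ w^2+|x|^2=w\}$$

minus the point where $w=0$. Under this identification $dy$ is a constant multiple of $w^{-r}$ times surface measure. The function $\rho$ extends to a $C^k$ function on $\Sigma$, and its derivatives of order at most $k$ are $O(w^K)$ for every $K$.

The functions $Q_0=w$ and $Q_l=w^dP_l$, $1\le l\le m$, are polynomials of degree at most $d$ in $(w,x)$. We apply resolution of singularities to them in the following form.

**Resolution theorem ([H]):** *Let $Q_0,\dots,Q_m$ be polynomials of degree at most $d$, none vanishing identically on $\Sigma$. There are a compact real-analytic manifold $\widetilde\Sigma$ and an analytic map $\pi:\widetilde\Sigma\to\Sigma$, which is a diffeomorphism off the null set where $\prod_lQ_l\circ\pi=0$, with the following property. Each point of $\widetilde\Sigma$ is the center of a coordinate system $z$ in which*

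$$Q_l\circ\pi=(\text{unit})\prod_iz_i^{N_{il}},\qquad \det D\pi=(\text{unit})\prod_iz_i^{\nu_i}. \tag{5.1}$$

*The nonnegative integers $N_{il}$ and $\nu_i$ may be taken to be at most a constant $C_1(r,d,m)$.*

The last sentence is a standard consequence of the algebraic form of Hironaka's theorem, which holds over any field of characteristic zero. Given an irreducible subvariety of the space of coefficients, one resolves over its function field. This resolution specializes, with the same multiplicities, on a nonempty Zariski open subset. Noetherian induction then covers the coefficient space by finitely many such subsets.

**Lemma 5.1:** *Let $b\ge1$ be an integer and let $\phi\ge0$ belong to $C_c^{rb}((-1,1)^r)$. For each $i$, let $m_i$ be the largest integer in $[0,b]$ such that $\partial_{z_i}^j\phi$ vanishes on $\{z_i=0\}$ for all $j<m_i$. Suppose that $a_i>-1-b$ for all $i$. Then*

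$$\int\phi(z)\prod_i|z_i|^{a_i}\,dz<\infty\quad\Longleftrightarrow\quad a_i+m_i>-1\ \text{ for all }i.$$

**Proof:** Taylor's formula with integral remainder, applied in each variable in turn, gives $\phi\le C\prod_i|z_i|^{m_i}$. This proves that the inequalities are sufficient.

Suppose that $a_i+m_i\le-1$ for some $i$. Then $m_i<b$, so $\partial_{z_i}^{m_i}\phi$ is nonzero at some point of $\{z_i=0\}$. By continuity we may assume that the other coordinates of this point are nonzero. Near it we have $\phi\ge c|z_i|^{m_i}$, and the integral diverges. ∎

**Proof of Theorem 1.1:** No $P_l$ is the zero polynomial, since $F_l\ne0$. We have

$$I(\epsilon)=\int_{\mathbb R^r}\rho\prod_l|P_l|^{-\epsilon_l}\,dy .$$

Cover $\widetilde\Sigma$ by finitely many coordinate cubes on whose closures (5.1) holds, and take a smooth partition of unity $\{\eta\}$ subordinate to them. Then $I(\epsilon)$ is finite exactly when, in each chart, the integral of Lemma 5.1 is finite with

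$$\phi=\eta\cdot(\rho\circ\pi),\qquad a_i=\nu_i+N_{i0}\Big(d\sum_{l=1}^m\epsilon_l-r\Big)-\sum_{l=1}^mN_{il}\epsilon_l. \tag{5.2}$$

If $N_{i0}>0$, then $\phi=O(|z_i|^K)$ for every $K$. In that case $m_i=b$, and the index $i$ imposes no condition. If $N_{i0}=0$, the condition $a_i+m_i>-1$ reads

$$\sum_{l=1}^mN_{il}\epsilon_l<\nu_i+m_i+1. \tag{5.3}$$

For a), use part (1) of the Main Theorem. Then $\phi$ is smooth, and Lemma 5.1 applies with $b$ as large as we like. So $I(\epsilon)<\infty$ if and only if (5.3) holds for every chart and every $i$ such that $\phi$ has finite order of vanishing $m_i$ along $\{z_i=0\}$. This is a finite list of the required form.

For b), choose for each $r$ an integer $b(r)$ such that the numbers in (5.2) satisfy $|a_i|<b(r)$ whenever $\max_l|\epsilon_l|\le M$ and $N_{il},\nu_i\le C_1(r,d,m)$. Use part (2) of the Main Theorem with $k(r)=rb(r)$. Then Lemma 5.1 applies on the whole cube $\max_l|\epsilon_l|\le M$, with $b=b(r)$. The integers in (5.3) are at most $C_1(r,d,m)+b(r)+1$, and $r$ is bounded in terms of $d$, $m$ and $M$. ∎

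**Proof of Theorem 1.2:** For a) and b) we use part (1) of the Main Theorem, so that $\mu_\psi$ is the image under $P$ of a Schwartz density $\rho$.

Let $Z$ be the closure of the set of values that $P$ takes at points where $DP$ has rank less than $m$. By the semialgebraic Sard theorem [BCR], $Z$ is semialgebraic and has dimension less than $m$.

Fix $\delta>0$. The polynomial $\det(DP\,DP^T)$ is positive on the closed semialgebraic set $\{y:\operatorname{dist}(P(y),Z)\ge\delta\}$. A continuous semialgebraic function on a closed semialgebraic set has polynomial growth [BCR], so the reciprocal of this determinant does. The columns $U_1,\dots,U_m$ of $DP^T(DP\,DP^T)^{-1}$ are therefore vector fields on this set whose derivatives all have polynomial growth. They satisfy $U_jP_l=\delta_{jl}$.

Let $\chi_0$ be a smooth function on $\mathbb R^m$ that is bounded together with each of its derivatives and vanishes within distance $\delta$ of $Z$. Integrating by parts along the $U_j$ shows that

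$$\int e^{i\zeta\cdot P}\,P^\beta\,\chi_0(P)\,\rho\,dy$$

decays rapidly in $\zeta$, for every multiindex $\beta$. Hence $\chi_0\mu_\psi$ has a Schwartz density. This proves a).

Now let $m=1$ and suppose $F$ is not constant. The level sets of $P$ are null, so $\mu_\psi$ has no atoms, and by a) it has a density $h$. Fix $c\in Z$ and apply the resolution theorem to $Q_0=w$ and $Q_1=w^d(P-c)$. In each chart,

$$(P-c)\circ\pi=(\text{unit})\prod_iz_i^{n_i},\qquad n_i=N_{i1}-dN_{i0}.$$

If some $n_i\ne0$, we absorb the absolute value of the unit into $z_i$, shrinking the chart, so that the unit becomes $\pm1$. We then pass to a finite cover. In a chart with all $n_i=0$, the function $|P-c|$ is bounded below.

Let $\chi\in C_c^\infty(\mathbb R)$ equal $1$ near $0$. Take its support so small that $\chi(P-c)$ vanishes on the charts with all $n_i=0$, and that $\chi(\cdot-c)$ vanishes near the other points of $Z$. The function $\chi(P-c)\rho$ is again a Schwartz function. So, for $\operatorname{Re}\zeta>0$, the Mellin transforms

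$$\mathcal M_\pm(\zeta)=\int_0^\infty u^\zeta\,\chi(\pm u)\,h(c\pm u)\,du$$

are finite sums of integrals

$$\int_{(0,\infty)^r}\phi(z)\prod_iz_i^{n_i\zeta+\nu_i}\,dz,\qquad (n_1,\dots,n_r)\neq0. \tag{5.4}$$

Here $\phi$ is smooth and compactly supported. It vanishes to infinite order on $\{z_i=0\}$ whenever $N_{i0}>0$, and in particular whenever $n_i<0$.

Only the variables with $N_{i0}=0$ and $n_i>0$ restrict the convergence of (5.4). Integrating by parts in these variables continues (5.4) meromorphically to $\mathbb C$. The poles have order at most $r$ and lie among the numbers

$$-\frac{\nu_i+j}{n_i},\qquad n_i>0,\quad j=1,2,\dots. \tag{5.5}$$

Repeated integration by parts with $z_i\partial_{z_i}$, for an index with $n_i\neq0$, shows that the continuation decays faster than any power of $|\operatorname{Im}\zeta|$ in each vertical strip.

We may therefore invert the Mellin transform and move the contour to the left. A pole at $-\alpha$ of order $l+1$ contributes $u^{\alpha-1}$ times a polynomial of degree $l$ in $\log u$. This gives (1.2), and the rapid decay permits termwise differentiation. We can take $L=r-1$, and for $q$ a common multiple of all the positive $n_i$. Neither depends on $\psi$.

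The density $h$ is the sum of a Schwartz function and the pieces $\chi(\cdot-c)h$, $c\in Z$. The Fourier transform of $\chi(u)u_+^{\alpha-1}(\log u)^l$ equals $\lambda^{-\alpha}$ times a polynomial of degree at most $l$ in $\log\lambda$, up to a rapidly decreasing error [AGV]. After enough terms of (1.2) are subtracted, the remainder has as many continuous derivatives as we wish. This gives (1.3) and proves b).

For c), let $C_1=C_1(r,d,1)$ and use part (2) of the Main Theorem with $k(r)=r\lceil MC_1\rceil$. The functions $\mathcal M_\pm$ depend only on $\mu_\psi$, $c$ and $\chi$. So, after shrinking the support of $\chi$, we can compute them from this second representation.

We again obtain integrals (5.4), now with $\phi\in C^{k(r)}$. When $N_{i0}>0$, the derivatives of $\phi$ of order at most $k(r)$ are $O(|z_i|^K)$ for every $K$. Integrating by parts $\lceil MC_1\rceil$ times in each variable with $N_{i0}=0$ and $n_i>0$ continues $\mathcal M_\pm$ to the half-plane $\operatorname{Re}\zeta>-M$.

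The poles in this half-plane have order at most $r$ and are of the form (5.5) with $n_i\le C_1$. Since $r$ is bounded in terms of $d$ and $M$, this proves c) for (1.2). The terms of (1.3) arise from those of (1.2) with the same $\alpha$ and with no increase in $l$, so c) holds for (1.3) as well. ∎
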